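\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cH}{\mathcal H}
\newcommand{\uP}{\underline\Phi}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\begin{center}
{\Large\bf K\"ahler Potentials, Green's Functions\\[4pt] and Eigenvalue Gaps}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
On a compact K\"ahler manifold with a Ricci lower bound, solutions of the
complex Monge-Amp\`ere equation are shown to obey the same lower bounds as
solutions of the linearized equation, with the same optimal constants and
with no smallness assumption. For non-negative Ricci curvature, this gives a
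form of Yau's $C^0$ estimate whose constant involves the diameter but not
the dimension. On a K\"ahler-Einstein Fano manifold, it bounds the potential
of any metric linearly by its Ricci potential and its $K$-energy, with a
constant governed by the eigenvalue gap. The tool is a Laplacian comparison
theorem for the initial velocity of a geodesic of K\"ahler potentials.
\end{abstract}

\section{Introduction}

Since the work of Yau \cite{Y}, the existence of canonical K\"ahler metrics
has turned on a $C^0$ estimate for the complex Monge-Amp\`ere equation. Yau
obtained it by Moser iteration. Ko{\l}odziej \cite{Ko} extended it by
pluripotential theory to densities in $L(\log L)^p$, $p>n$. Later proofs use
the Alexandrov-Bakelman-Pucci principle \cite{Bl}, envelopes \cite{GLu},
auxiliary Monge-Amp\`ere equations \cite{GPT}, the Green's function of the
unknown metric \cite{LWZ}, or a heat flow \cite{El}. On a Fano manifold the
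equation has the unfavorable sign, and one needs in addition the properness
of the $K$-energy \cite{T,PSSW,DR}.

\smallskip
Guo, Phong and Sturm \cite{GPS} combined properness with Ko{\l}odziej's
theorem to characterize the existence of a K\"ahler-Einstein metric by a
uniform eigenvalue gap over families of metrics. Their result suggests that
the nonlinear problem is controlled by linear data. The estimates above do
not say how, since they do not identify the optimal constants. In this paper
we show that the optimal constant in the nonlinear lower bound is
\emph{equal} to the optimal constant for the linearized equation. It can be
read off from the Green's function of the background metric alone.

\smallskip
To state the results, let $(X,\omega)$ be a compact connected K\"ahler
manifold of dimension $n$, with $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$.
The operator $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ is half the
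Riemannian Laplacian. We write $\lambda_1$ for the first positive eigenvalue
of $-\Delta$, and $D$ for the diameter. Let $\cH$ be the set of smooth $\vp$
with $\omega_\vp=\omega+\ddb\vp>0$, and put
\[
dV=\frac{\omega^n}{\int_X\omega^n},\qquad
dV_\vp=\frac{\omega_\vp^n}{\int_X\omega^n},\qquad
E(\vp)=\frac1{(n+1)\int_X\omega^n}\sum_{j=0}^n
\int_X\vp\,\omega_\vp^j\wedge\omega^{n-j}.
\]
Fix a real number $\kappa$ with $\Ric(\omega)\ge\kappa\omega$. For
$\vp\in\cH$, define $f$ by the Monge-Amp\`ere equation
\begin{equation}\label{MA}
(\omega+\ddb\vp)^n=e^{f-\kappa\vp}\,\omega^n .
\end{equation}
Its linearization at $\vp=0$ is $(\Delta+\kappa)\vp=f$.

Suppose that $\kappa<\lambda_1$, which is automatic if $\kappa\le0$. Let
$G(x,y)$ be the kernel, with respect to $dV$, of the inverse of
$-(\Delta+\kappa)$ on functions of mean zero. It is symmetric, has mean zero
in each variable, and tends to $+\infty$ on the diagonal. Set
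\begin{equation}\label{w}
w_x=G(x,\cdot)-\min_X G(x,\cdot)\ \ge0,\qquad
\Gamma=-\min_{X\times X}G=\max_x\int_Xw_x\,dV .
\end{equation}
A star denotes the non-increasing rearrangement on $(0,1)$. The function $f$
is always rearranged with respect to $dV_\vp$, and weights such as $w_x$
with respect to $dV$.

\begin{theorem}\label{thm1}
Assume that $\Ric(\omega)\ge\kappa\omega$ and $\kappa<\lambda_1$. Let
$\vp\in\cH$ satisfy \eqref{MA} and $E(\vp)=0$. Then for every $x\in X$,
\begin{equation}\label{main}
-\vp(x)\le\int_0^1w_x^*(s)\,f^*(s)\,ds .
\end{equation}
In particular, if $n<p\le\infty$ and $1/p+1/q=1$, then
\begin{equation}\label{mainp}
-\vp(x)\le\|w_x\|_{L^q(dV)}\,\|f_+\|_{L^p(dV_\vp)},
\qquad\quad -\inf_X\vp\le\Gamma\,\sup_Xf .
\end{equation}
For every such $(X,\omega,\kappa)$, and every $x$ and $p$, the constants
$\|w_x\|_{L^q}$ and $\Gamma$ in \eqref{mainp} are the best possible.
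\end{theorem}

For the linear equation, \eqref{main} is Green's formula combined with the
Hardy-Littlewood inequality. The theorem says that it survives unchanged for
the nonlinear equation, however large $f$ may be. When $\kappa=0$ we have
$\|f_+\|^p_{L^p(dV_\vp)}=\int e^ff_+^p\,dV$, so Ko{\l}odziej's exponent
$p>n$ is just the exponent dual to the integrability of the Green's
function.

\medskip
The case $\kappa=0$ includes all Calabi-Yau metrics. Here $\Gamma$ has a
bound that involves neither the dimension nor the volume.

\begin{theorem}\label{thm2}
Assume that $\Ric(\omega)\ge0$, and take $\kappa=0$. Then $\Gamma\le6D^2$.
If $\vp\in\cH$ and $\omega_\vp^n=e^F\omega^n$, then
\begin{align}
E(\vp)-\inf_X\vp&\le 6D^2\,\sup_XF,\label{2a}\\
\osc_X\vp&\le 6D^2\,\min\{n+1,\ e^{-\inf F}\}\ \osc_XF .\label{2b}
\end{align}
Moreover, every $\vp\in\cH$ satisfies
\begin{equation}\label{2c}
\int_Xe^{-(\vp-E(\vp))/\Gamma}\,dV\le1 .
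\end{equation}
\end{theorem}

We turn to the setting of \cite{GPS}. Let $\Ric(\omega)=\omega$ and
$\kappa=1$. By the theorem of Matsushima and Futaki \cite{Fu}, we have
$\lambda_1\ge1$, and the functions in $\mathfrak h=\ker(\Delta+1)$ have
holomorphic gradients. The \emph{eigenvalue gap} $\mu$ is the smallest
positive eigenvalue of $-\Delta-1$. We define $w_x$ and $\Gamma$ by
\eqref{w}, where $G$ now inverts $-(\Delta+1)$ on the orthogonal complement
of $\mathbb R\oplus\mathfrak h$ and vanishes on $\mathbb R\oplus\mathfrak h$.

For a K\"ahler metric $\omega'\in[\omega]$, let $K(\omega')$ be its
$K$-energy relative to $\omega$. Let $u$ be its Ricci potential, defined by
$\Ric(\omega')-\omega'=-\ddb u$ and $\int e^{-u}\omega'^n=\int\omega'^n$.
Let $\bar u$ be the mean of $u$ with respect to $\omega'^n$.

\begin{theorem}\label{thm3}
Let $\omega$ be a K\"ahler-Einstein metric on a Fano manifold $X$. Then
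\begin{equation}\label{3a}
\frac1\mu\le\Gamma\le900\,n^2\Big(1+2\log(30n)+\frac1\mu\Big).
\end{equation}
For every K\"ahler metric $\omega'\in[\omega]$ there is a holomorphic
automorphism $\sigma$ such that, writing $\sigma^*\omega'=\omega_\vp$ with
$E(\vp)=0$,
\begin{align}
-\inf_X\vp&\le\Gamma\,\big(\sup_Xu-\bar u+K(\omega')\big),\label{3b}\\
\|\vp\|_{C^0}&\le C_n\Big(1+\frac1\mu\Big)\big(\|u\|_{C^0}+K(\omega')\big).
\label{3c}
\end{align}
Here $C_n$ depends only on $n$. If $X$ has no non-zero holomorphic vector
fields, then $\sigma$ is the identity and the constant $\Gamma$ in
\eqref{3b} is the best possible.
\end{theorem}

On the families considered in \cite{GPS}, both $\|u\|_{C^0}$ and $K$ are at
most $A$. The $C^0$ bound for the potentials, obtained there with an
unspecified constant, is therefore linear in $A$, and depends on $X$ only
through $n$ and $\mu$. The proof of Theorem \ref{thm3} uses neither
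properness nor Ko{\l}odziej's theorem.

\bigskip
The method is as follows. Concavity of $\log\det$ makes $\vp$ a subsolution
of the linearized equation, which gives upper bounds for $\vp$. A lower
bound requires a supersolution, and we find one in the initial velocity $H$
of the geodesic from $0$ to $\vp$. This function lies below $\vp$ and has
mean $E(\vp)$. We prove that $(\Delta+\kappa)H$ is dominated by $f$ in the
sense of rearrangements (Lemma \ref{key}), and then apply Green's formula to
$H$.

The underlying mechanism is the subharmonicity of the logarithm of the
volume form along the Monge-Amp\`ere foliation. This is known from the proofs
of the convexity of the $K$-energy by Chen-Tian \cite{CT}, Berman-Berndtsson
\cite{BB} and Chen-Li-P\u aun \cite{CLP}. Berman-Darvas-Lu \cite{BDL} deduced
the convexity of the entropy under a Ricci lower bound. Our contribution is
to apply this mechanism to the truncations of $f$ rather than to its mean,
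and to read the derivative at the initial point as a differential inequality
for $H$. The form of \eqref{main} is in the spirit of Talenti \cite{Ta}, but
no isoperimetric inequality or model space is involved.

\section{Estimates for the initial velocity of a geodesic}

In this section $\kappa$ is any real number with
$\Ric(\omega)\ge\kappa\omega$, and $\vp\in\cH$ is not normalized. Let
$Y=X\times\Sigma$, where
\[
\Sigma=\{\tau=t+i\theta:\ 0\le t\le1,\ \theta\in\mathbb R/2\pi\mathbb Z\}.
\]
Forms on $X$ are pulled back to $Y$ without change of notation.

By Chen \cite{C}, there is a unique continuous $\omega$-plurisubharmonic
function $\Phi$ on $Y$ with $(\omega+\ddb\Phi)^{n+1}=0$, equal to $0$ at
$t=0$ and to $\vp$ at $t=1$. This is the weak geodesic from $0$ to $\vp$. It
is the largest continuous $\omega$-plurisubharmonic function whose boundary
values are at most these. It is independent of $\theta$ and convex in $t$.

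Choose $B>0$ so large that $\uP=t\vp-Bt(1-t)$ satisfies
$\underline\Theta=\omega+\ddb\uP>0$ on $Y$. Then $\uP\le\Phi\le t\vp$. Hence
the initial velocity
\[
H=H_\vp=\lim_{t\downarrow0}\ \Phi(\cdot,t)/t
\]
exists and is bounded. It satisfies
\begin{equation}\label{Hprop}
H_\vp\le\vp,\qquad\quad
\|H_\vp-H_\psi\|_{L^\infty}\le\|\vp-\psi\|_{C^0}\quad(\psi\in\cH).
\end{equation}
For the second inequality, subtract $t\|\vp-\psi\|_{C^0}$ from either
geodesic and use the maximality of the other.

\subsection{Smooth approximations}

We use a variant of Chen's $\e$-geodesics, chosen so that the metric on $Y$
inherits the Ricci lower bound. Their existence comes from the following
theorem of Guan and Li \cite[Theorem 1.1]{GL}.

Let $Y$ be a compact Hermitian manifold with smooth boundary, of dimension
$m\ge2$, with a volume form $\Omega$. Let $\chi$ be a smooth real
$(1,1)$-form, and let $\Psi>0$ be smooth on $Y\times\mathbb R$. Suppose that
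a smooth function $\underline v$ satisfies $\chi+\ddb\underline v>0$ and
$(\chi+\ddb\underline v)^m\ge\Psi(y,\underline v)\Omega$. Then there is
$v\in C^\infty(Y)$ with $\chi+\ddb v>0$,
$(\chi+\ddb v)^m=\Psi(y,v)\Omega$, and $v=\underline v$ on $\partial Y$.

\medskip
Put $\Omega=(n+1)\,\omega^n\wedge i\,d\tau\wedge d\bar\tau$. In the rest of
this section, constants may depend on $\omega,\kappa,\vp$, but not on $\e$.

\begin{lemma}\label{approx}
For small $\e>0$ there is $\Phi_\e\in C^\infty(Y)$, with the same boundary
values as $\Phi$, such that $\Theta=\omega+\ddb\Phi_\e>0$ and
\begin{equation}\label{eps}
\Theta^{n+1}=\e\,e^{-\kappa\Phi_\e}\,\Omega,\qquad\quad
0\le\Phi-\Phi_\e\le C\e^{1/(n+1)}\,t .
\end{equation}
\end{lemma}

{\it Proof.} Let $b$ be a bounded smooth function on $\mathbb R$ with
$b(s)=s$ for $|s|\le\|\vp\|_{C^0}+B$. Let $C_0=\sup e^{-\kappa b}$, and
choose $c_0>0$ with $\underline\Theta^{n+1}\ge c_0\Omega$. Define $\eta>0$ by
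$c_0\eta^{n+1}=2C_0\e$, and take $\e$ so small that $\eta<1$. Then $\uP$ is a
subsolution of
\[
\Theta^{n+1}=\e\,e^{-\kappa b(\Phi_\e)}\,\Omega ,
\]
so this equation has a smooth solution with the required boundary values. We
claim that
\begin{equation}\label{sandwich}
(1-\eta)\Phi+\eta\uP\le\Phi_\e\le\Phi .
\end{equation}
The right inequality is the maximality of $\Phi$. If the left one fails, then
$(1-\eta)\Phi+\eta\uP-\Phi_\e$ has an interior maximum at some point $y$. Up
to a constant, the smooth function $\Phi_\e-\eta\uP$ touches the
$(1-\eta)\omega$-plurisubharmonic function $(1-\eta)\Phi$ from above at $y$.
Hence $\Theta\ge\eta\underline\Theta$ at $y$, and so
$\Theta^{n+1}\ge2C_0\e\,\Omega$ there. This contradicts the equation.

By \eqref{sandwich} we have $\uP\le\Phi_\e\le t\vp$, so that
$b(\Phi_\e)=\Phi_\e$. Also
$0\le\Phi-\Phi_\e\le\eta(t\vp-\uP)\le\eta Bt$. Q.E.D.

\medskip
We do not need $\Phi_\e$ to be independent of $\theta$. We write
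$\langle\cdot\rangle$ for the average over $\theta$, and set
\[
h_\e=\big\langle\partial_t\Phi_\e|_{t=0}\big\rangle\in C^\infty(X).
\]
By \eqref{eps}, $h_\e\to H$ uniformly. In particular $H$ is continuous.

Let $\omega_\tau$ be the restriction of $\Theta$ to $X\times\{\tau\}$, and
let $dV_\tau$ be its normalized volume form. Define $c>0$ by
\[
\Theta^{n+1}=(n+1)\,c\,\omega_\tau^n\wedge i\,d\tau\wedge d\bar\tau .
\]
Cramer's rule gives $c=|d\tau|_\Theta^{-2}$. The equation in \eqref{eps}
becomes
\begin{equation}\label{c}
c\,\omega_\tau^n=\e\,e^{-\kappa\Phi_\e}\omega^n,\qquad\text{so that}\qquad
\int_Xc\,dV_\tau\le C\e .
\end{equation}

\begin{lemma}\label{mean}
We have $\int_XH\,dV=E(\vp)$.
\end{lemma}

{\it Proof.} The first variation of $E$ is
$\partial_\tau E(\Phi_\e)=\int\partial_\tau\Phi_\e\,dV_\tau$.
Differentiating again and integrating by parts gives
$\partial_\tau\partial_{\bar\tau}E(\Phi_\e)=\int c\,dV_\tau=O(\e)$. Since
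$\partial_\tau\partial_{\bar\tau}=\frac14(\partial_t^2+\partial_\theta^2)$,
the function $\langle E(\Phi_\e)\rangle$ of $t$ has second derivative
$O(\e)$. Its values at $0$ and $1$ are $0$ and $E(\vp)$, and its derivative
at $0$ is $\int h_\e\,dV$. Now let $\e\to0$. Q.E.D.

\subsection{The Laplacian comparison}

Consider the smooth function on $Y$ given by
\[
f_\e=\log\frac{\omega_\tau^n}{\omega^n}+\kappa\Phi_\e .
\]
With $f$ as in \eqref{MA}, it satisfies
\begin{equation}\label{bdry}
f_\e|_{t=0}=0,\qquad f_\e|_{t=1}=f,\qquad
\big\langle\partial_tf_\e|_{t=0}\big\rangle=(\Delta+\kappa)h_\e .
\end{equation}

\begin{lemma}\label{bochner}
We have $\Delta_\Theta f_\e\ge\kappa$ on $Y$.
\end{lemma}

{\it Proof.} By \eqref{eps},
\[
\Ric(\Theta)=\Ric(\omega)+\kappa\,\ddb\Phi_\e\ge\kappa\,\Theta .
\]
By \eqref{c}, $f_\e=\log(\e/c)=\log\e+\log|\alpha|^2_\Theta$, where
$\alpha=d\tau$ is a nowhere vanishing holomorphic $1$-form. The Bochner
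formula on $(Y,\Theta)$ reads
$\Delta_\Theta|\alpha|^2=|\nabla\alpha|^2+\Ric(\Theta)(\alpha,\bar\alpha)$.
Since $\big|\partial|\alpha|^2\big|^2\le|\alpha|^2|\nabla\alpha|^2$, we
obtain
\[
\Delta_\Theta\log|\alpha|^2\ge
\frac{\Ric(\Theta)(\alpha,\bar\alpha)}{|\alpha|^2}\ge\kappa .
\]
Q.E.D.

\begin{lemma}\label{trunc}
There is a constant $C$ such that, for all $a\in\mathbb R$ and all small
$\e$,
\begin{equation}\label{icx}
\int_X\big((\Delta+\kappa)h_\e-a\big)_+\,dV\le\int_X(f-a)_+\,dV_\vp+C\e .
\end{equation}
\end{lemma}

{\it Proof.} Let $v$ be smooth on $Y$. The form $\Theta$ is closed,
integration over $X$ commutes with $\partial$ and $\bar\partial$, and
$(n+1)\,\ddb v\wedge\Theta^n=(\Delta_\Theta v)\,\Theta^{n+1}$. Therefore
\begin{equation}\label{fiber}
\partial_\tau\partial_{\bar\tau}\int_Xv\,dV_\tau
=\int_X(\Delta_\Theta v)\,c\,dV_\tau .
\end{equation}
Take $v=\chi(f_\e-at)$, where $\chi$ is smooth and convex with
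$0\le\chi'\le1$. The function $t$ is pluriharmonic, so Lemma \ref{bochner}
gives
\[
\Delta_\Theta v\ge\chi'(f_\e-at)\,\Delta_\Theta f_\e\ge-|\kappa| .
\]
By \eqref{c} and \eqref{fiber}, the function
$\langle\int v\,dV_\tau\rangle+C\e t^2$ is convex in $t$, with $C$
independent of $\chi$ and $a$. Let $\chi(s)$ tend uniformly to $s_+$. It
follows that $I(t)+C\e t^2$ is convex on $[0,1]$, where
\[
I(t)=\Big\langle\int_X(f_\e-at)_+\,dV_\tau\Big\rangle .
\]
Since $I(0)=0$, we get $I'(0+)\le I(1)+C\e$.

By \eqref{bdry}, $I(1)=\int(f-a)_+\,dV_\vp$. As $t\downarrow0$, we have
$f_\e/t\to\partial_tf_\e|_{t=0}$ uniformly. Hence, by Jensen's inequality in
$\theta$,
\[
I'(0+)=\Big\langle\int_X\big(\partial_tf_\e|_{t=0}-a\big)_+dV\Big\rangle
\ge\int_X\big((\Delta+\kappa)h_\e-a\big)_+\,dV .
\]
Q.E.D.

\medskip
We can now prove the comparison theorem on which all our results rest.

\begin{lemma}\label{key}
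Let $\Ric(\omega)\ge\kappa\omega$, and let $\vp\in\cH$ satisfy \eqref{MA}.
Then for every smooth function $w\ge0$ on $X$,
\begin{equation}\label{comparison}
\int_XH_\vp\,(\Delta+\kappa)w\,dV\le\int_0^1w^*(s)\,f^*(s)\,ds .
\end{equation}
In particular, $(\Delta+\kappa)H_\vp\le\sup_Xf$ in the sense of
distributions.
\end{lemma}

{\it Proof.} Put $\nu_\e=(\Delta+\kappa)h_\e$. Let $S\subset X$ be
measurable, with $dV$-measure $s$. Take $a=f^*(s)$, where $f^*(0)=\sup f$
and $f^*(1)=\inf f$. By Lemma \ref{trunc},
\[
\int_S\nu_\e\,dV\le as+\int_X(\nu_\e-a)_+\,dV
\le as+\int_0^1(f^*-a)_+\,ds'+C\e=\int_0^sf^*\,ds'+C\e .
\]
Apply this to $S=\{w>r\}$ and integrate over $0<r<\sup w$. This gives
\[
\int_Xh_\e\,(\Delta+\kappa)w\,dV=\int_Xw\,\nu_\e\,dV
\le\int_0^1w^*f^*\,ds+C\e\sup w .
\]
Since $h_\e\to H$ uniformly, \eqref{comparison} follows. Q.E.D.

\medskip
Taking $w=1$ and using Lemma \ref{mean}, we also obtain
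\begin{equation}\label{pos}
\int_Xf\,dV_\vp\ge\kappa E(\vp).
\end{equation}

\section{Proof of Theorem 1}

Since $E(\vp)=0$, the function $H$ has mean zero. Let $\rho\ge0$ be smooth,
and set
\[
w=\int_X\rho(x)\,w_x\,dV(x).
\]
Then $w\ge0$, and $w$ differs by a constant from $\int G(x,\cdot)\rho(x)\,dV(x)$.
Hence $w$ is smooth, and $(\Delta+\kappa)w+\rho$ is constant. By
\eqref{Hprop} and Lemma \ref{key},
\begin{equation}\label{dual}
-\int_X\vp\rho\,dV\le-\int_XH\rho\,dV=\int_XH\,(\Delta+\kappa)w\,dV
\le\Lambda(w),
\end{equation}
where $\Lambda(w)=\int_0^1w^*f^*\,ds$.

By the Hardy-Littlewood theorem, $\Lambda(w)$ is the supremum of
$\int wg\,dV$ over all $g$ on $(X,dV)$ with $g^*=f^*$. Thus $\Lambda$ is
sublinear, and it is Lipschitz on $L^1$ because $f$ is bounded. It follows
that
\[
-\int_X\vp\rho\,dV\le\int_X\rho(x)\,\Lambda(w_x)\,dV(x)
\]
for all smooth $\rho\ge0$. The map $x\mapsto w_x$ is continuous into $L^1$.
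Hence $-\vp(x)\le\Lambda(w_x)$ for every $x$, which is \eqref{main}.

The first inequality in \eqref{mainp} follows from H\"older's inequality.
Here $w_x\in L^q$ because $G$ has the usual singularity of a Green's function
in real dimension $2n$. The second inequality is the case $p=\infty$, since
$\sup f\ge0$ by \eqref{pos}.

\medskip
It remains to show that the constants are optimal. Fix $x$ and a smooth
function $v\ge0$, $v\not\equiv0$. Given $\delta>0$, choose a smooth
$\rho\ge0$ with $\int\rho\,dV=\int v\,dV$ and $\int w_x\rho\,dV<\delta$. This
is possible by concentrating $\rho$ near a zero of $w_x$. Let $\nu=v-\rho$,
and let $\psi$ be the solution of $(\Delta+\kappa)\psi=\nu$ with mean zero.
Then
\[
-\psi(x)=\int_Xw_x\,\nu\,dV\ge\int_Xw_x\,v\,dV-\delta,\qquad
\|\nu_+\|_{L^p}\le\|v\|_{L^p}.
\]
For small $s>0$, the function $\vp_s=s\psi-E(s\psi)$ lies in $\cH$ and has
$E(\vp_s)=0$. We have $\vp_s=s\psi+O(s^2)$, and the corresponding function in
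\eqref{MA} is $f_s=s\nu+O(s^2)$, uniformly on $X$. Also
$dV_{\vp_s}=(1+O(s))\,dV$.

Suppose that the first inequality in \eqref{mainp} holds at $x$ with a
constant $C$. Apply it to $\vp_s$, divide by $s$, and let first $s$ and then
$\delta$ tend to $0$. We get $\int w_xv\,dV\le C\|v\|_{L^p}$ for all smooth
$v\ge0$, so $C\ge\|w_x\|_{L^q}$. Taking $p=\infty$ and maximizing over $x$
shows that $\Gamma$ is optimal as well. This proves Theorem \ref{thm1}.

\section{Proof of Theorem 2}

Let $P_t=e^{t\Delta}$, with kernel $p_t(x,y)$ with respect to $dV$. We use
the Harnack inequality of F.-Y. Wang \cite{W}. In our normalization it states
that if $\Ric(\omega)\ge\kappa\omega$, then
\begin{equation}\label{wang}
\big(P_sv(x)\big)^2\le P_s(v^2)(y)\,
\exp\Big(\frac{\kappa\,d(x,y)^2}{e^{\kappa s}-1}\Big).
\end{equation}
For $\kappa=0$ the exponent is read as $d(x,y)^2/s$.

Take $\kappa=0$, $s=D^2$ and $v=p_s(x,\cdot)^{1/2}$. By Jensen's inequality,
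$P_sv(x)=\int p_s(x,\cdot)^{3/2}\,dV\ge1$. Therefore $p_{2D^2}\ge1/e$
everywhere.

Now let $h$ be smooth with mean zero and $\Delta h\le1$, and let $x$ be a
minimum point of $h$. Then
\[
-\frac1e\,h(x)=\frac1e\int_X\big(h-h(x)\big)\,dV
\le P_{2D^2}h(x)-h(x)\le2D^2 .
\]
This applies to $h=\int G(\cdot,y)\rho(y)\,dV(y)$ for any smooth probability
density $\rho$, since $\Delta h=1-\rho$. Hence $\Gamma\le2eD^2\le6D^2$, and
\eqref{2a} follows from Theorem \ref{thm1} applied to $\vp-E(\vp)$.

\medskip
To prove \eqref{2b}, put $a=\sup F\ge0$, $b=-\inf F\ge0$ and
$\bar\vp=\int\vp\,dV$. The arithmetic-geometric mean inequality gives
\begin{equation}\label{sub}
\Delta\vp\ge n\big(e^{F/n}-1\big)\ge F .
\end{equation}
Thus $\vp(x)-\bar\vp=-\int w_x\,\Delta\vp\,dV\le\Gamma b$ for all $x$. Since
$E(\vp)-\inf\vp\le\Gamma a$, we obtain
\begin{equation}\label{osc}
\osc\vp\le\Gamma(a+b)+\big(\bar\vp-E(\vp)\big).
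\end{equation}
We estimate the last term in two ways. First, the definition of $E$ gives
$(n+1)E(\vp)\ge\bar\vp+n\inf\vp$, that is,
\begin{equation}\label{J}
\bar\vp-E(\vp)\le n\,\big(E(\vp)-\inf\vp\big).
\end{equation}
This is at most $n\Gamma a$. Second, the concavity of $E$ gives
\begin{equation}\label{concave}
E(\vp)-E(\psi)\ge\int_X(\vp-\psi)\,dV_\vp\qquad(\vp,\psi\in\cH).
\end{equation}
With $\psi=0$ this yields
\[
\bar\vp-E(\vp)\le\int_X(\vp-\inf\vp)(1-e^F)\,dV\le(1-e^{-b})\osc\vp .
\]
Inserting either bound in \eqref{osc} proves \eqref{2b}.

\medskip
Finally we prove \eqref{2c}. Let $\gamma=1/\Gamma$, and add a constant to
$\vp$ to obtain $\vp_0$ with $\int e^{-\gamma\vp_0}dV=1$. We must show that
$E(\vp_0)\le0$. Using Yau's theorem \cite{Y}, define $\vp_{j+1}\in\cH$
inductively by
\[
dV_{\vp_{j+1}}=e^{-\gamma\vp_j}\,dV,\qquad
\int_Xe^{-\gamma\vp_{j+1}}\,dV=1 .
\]
Then $\int e^{-\gamma(\vp_{j+1}-\vp_j)}\,dV_{\vp_{j+1}}=1$. Jensen's
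inequality and \eqref{concave} give $E(\vp_{j+1})\ge E(\vp_j)$.

The numbers $m_j=-\inf\vp_j$ are non-negative by the normalization. Theorem
\ref{thm1} gives
\[
E(\vp_{j+1})+m_{j+1}\le\Gamma\gamma\,m_j=m_j .
\]
Hence $0\le m_j\le m_0-jE(\vp_0)$ for all $j$, which forces $E(\vp_0)\le0$.
This proves Theorem \ref{thm2}.

\section{Proof of Theorem 3}

In this section $\Ric(\omega)=\omega$ and $\kappa=1$. We begin with the
linear estimate \eqref{3a}.

Let $\psi\ne0$ satisfy $(\Delta+1)\psi=-\mu\psi$, and let $x$ be a minimum
point of $\psi$. Then $\psi(x)<0$, and
\[
-\psi(x)=\int_Xw_x\,(-\mu\psi)\,dV\le\Gamma\mu\,\big(-\psi(x)\big).
\]
Hence $\Gamma\ge1/\mu$.

For the upper bound, Myers' theorem gives $D^2\le(2n-1)\pi^2$. Put
$s=\log(30n)$ and $T=2s$, so that $D^2/(e^s-1)\le\pi^2/15<\log2$. Apply
\eqref{wang} with $v=p_s(x,\cdot)$ and integrate in $y$. This gives
$p_T(x,x)\le2$.

Let $e_0=1,e_1,e_2,\dots$ be an orthonormal basis of real eigenfunctions of
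$-\Delta$, with eigenvalues $\lambda_j$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{heat}
p_T(x,y)\le2,\qquad\sum_{j\ge1}e^{-\lambda_jT}|e_j(x)e_j(y)|\le1 .
\end{equation}
Testing against each eigenfunction shows that
\[
G(x,y)=\int_0^Te^tp_t(x,y)\,dt-(e^T-1)-T\sum_{\lambda_j=1}e_j(x)e_j(y)
+\sum_{\lambda_j>1}\frac{e^{(1-\lambda_j)T}}{\lambda_j-1}\,e_j(x)e_j(y).
\]
The first term is non-negative. By \eqref{heat}, we get
$G\ge-e^T(1+T+1/\mu)$. Since $e^T=900n^2$, this proves \eqref{3a}.

\medskip
Now write $\omega'=\omega_\psi$ with $E(\psi)=0$, and let
$f'=\log(\omega_\psi^n/\omega^n)+\psi$. Then
$\Ric(\omega')-\omega'=-\ddb f'$, so $f'-u$ is constant. Since $\omega$ is
K\"ahler-Einstein, the standard formula for the $K$-energy reads
\[
K(\omega')=\int_X\Big(\log\frac{\omega_\psi^n}{\omega^n}+\psi\Big)dV_\psi-E(\psi)
=\int_Xf'\,dV_\psi .
\]
Therefore
\begin{equation}\label{fu}
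f'=u-\bar u+K(\omega'),
\end{equation}
and $K(\omega')\ge0$ by \eqref{pos}. The next lemma removes the kernel of
$\Delta+1$.

\begin{lemma}\label{gauge}
There are an automorphism $\sigma$ and $\vp\in\cH$ such that
$\omega_\vp=\sigma^*\omega'$, $E(\vp)=0$,
$\omega_\vp^n=e^{\sigma^*f'-\vp}\,\omega^n$, and $H_\vp$ is orthogonal to
$\mathfrak h$.
\end{lemma}

{\it Proof.} For a real function $h\in\mathfrak h$, let $\sigma_t$ be the
flow of half the Riemannian gradient of $h$. This flow is holomorphic. Put
$\xi_t=\int_0^t\sigma_s^*h\,ds$. Then
\[
\sigma_t^*\omega=\omega_{\xi_t},\qquad
\ddot\xi_t=\sigma_t^*|\partial h|^2_\omega
=|\partial\dot\xi_t|^2_{\omega_{\xi_t}} .
\]
So $\xi_t$ is a smooth geodesic, and by uniqueness $H_{\xi_1}=h$. Moreover,
\[
\frac d{dt}\log\frac{\sigma_t^*\omega^n}{\omega^n}=\sigma_t^*\Delta h=-\dot\xi_t,
\qquad\quad
\frac d{dt}E(\xi_t)=\int_Xh\,dV=0 .
\]
Hence $\sigma_1^*\omega^n=e^{-\xi_1}\omega^n$ and $E(\xi_1)=0$.

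Set $\vp^h=\xi_1+\sigma_1^*\psi$. Then $\omega_{\vp^h}=\sigma_1^*\omega'$ and
$\omega_{\vp^h}^n=e^{\sigma_1^*f'-\vp^h}\omega^n$. The cocycle property of
$E$ gives $E(\vp^h)=E(\xi_1)+E(\psi)=0$.

Let $\Pi$ be the $L^2(dV)$ projection onto $\mathfrak h$. By \eqref{Hprop},
the map $h\mapsto h-\Pi H_{\vp^h}$ is continuous on $\mathfrak h$, and
\[
\|h-\Pi H_{\vp^h}\|_{L^2}\le\|H_{\xi_1}-H_{\vp^h}\|_{L^\infty}
\le\|\psi\|_{C^0}.
\]
It therefore maps the closed ball of radius $\|\psi\|_{C^0}$ in the
finite-dimensional space $\mathfrak h$ to itself. By Brouwer's theorem it has
a fixed point $h$, and for this $h$ we have $\Pi H_{\vp^h}=0$. Take
$\sigma=\sigma_1$ and $\vp=\vp^h$. Q.E.D.

\medskip
Fix $\sigma$ and $\vp$ as in the lemma, and let $f=\sigma^*f'$. For $w$ as in
Section 3, we now have $(\Delta+1)w+\rho\in\mathbb R\oplus\mathfrak h$. The
function $H_\vp$ is orthogonal to this space, by Lemmas \ref{mean} and
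\ref{gauge}. So \eqref{dual} remains valid, and hence so do \eqref{main} and
\eqref{mainp}. Together with \eqref{fu}, this proves \eqref{3b}.

If there are no non-zero holomorphic vector fields, then $\mathfrak h=0$ and
$\lambda_1>1$. In that case $\sigma$ is the identity, and $\Gamma$ is optimal
by Theorem \ref{thm1}.

\medskip
It remains to bound $\vp$ from above. The inequality \eqref{sub}, with
$F=f-\vp$, gives $(\Delta+1)\vp\ge f$. Hence
$\frac d{dt}(e^tP_t\vp)\ge-e^t\|f\|_{C^0}$, and
\[
\vp\le e^TP_T\vp+e^T\|f\|_{C^0}.
\]
Since $E(\vp)=0$, we have $\inf\vp\le0$. By \eqref{heat} and \eqref{J},
\[
P_T\vp\le P_T(\vp-\inf\vp)\le2(\bar\vp-\inf\vp)\le2(n+1)(-\inf\vp).
\]
Combining these inequalities with \eqref{3b}, we find
\[
\|\vp\|_{C^0}\le900\,n^2\big(2(n+1)\Gamma+1\big)\,\|f\|_{C^0}.
\]
By \eqref{fu}, $\|f\|_{C^0}\le2\|u\|_{C^0}+K(\omega')$. Now \eqref{3c}
follows from \eqref{3a}, and Theorem \ref{thm3} is proved.

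\section{Further remarks}

The optimality in Theorem \ref{thm1} was tested on small data, but linear
growth in $\sup f$ is also the correct order for large data. On the round
$\mathbb P^1$ with $\Ric(\omega)=\omega$, let $y\in[0,1]$ be the height
function and let $\vp=2\log(1-y+e^sy)$, $s>0$. Then
$\omega_\vp=e^F\omega$ with $E(\vp)-\inf\vp=s=\sup F$. We do not claim that
the numerical constant in Theorem \ref{thm2}, or the dependence on $n$ in
Theorem \ref{thm3}, is optimal.

\medskip
The inequality \eqref{2c} has an algebraic consequence. Let $L$ be ample and
$\omega\in2\pi c_1(L)$. By K. Zhang \cite{Z}, the stability threshold
$\delta(L)$ is the supremum of the $\gamma$ for which
$\int e^{-\gamma(\vp-E(\vp))}dV$ is bounded on $\cH$. So if
$\Ric(\omega)\ge0$, then in every dimension
\[
\delta(L)\ge\frac1\Gamma\ge\frac1{6D^2}.
\]

\medskip
Lemma \ref{key} also gives short proofs of two known theorems on Fano
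manifolds. If $\omega'$ is a second K\"ahler-Einstein metric, then $u=0$.
Also $K(\omega')=0$, by \eqref{pos} applied from both ends. So \eqref{3c}
gives $\sigma^*\omega'=\omega$, which is the uniqueness theorem of
Bando-Mabuchi \cite{BM}.

For properness, take $0\le\rho\le1$ in \eqref{dual}. Then $0\le w\le\Gamma$,
and letting $\rho$ approximate the indicator of $\{H<0\}$ gives
$\int|H|\,dV\le2\Gamma\int f_+\,dV_\vp$. The left side is the distance
$d_1(0,\vp)$ of Darvas \cite{Da}. The inequality of Ding-Tian \cite{DT} gives
$\int f_-\,dV_\vp\le\int e^{-f}dV_\vp=\int e^{-\vp}dV\le1$. Therefore
\[
K(\omega')\ge\frac{d_1(0,\vp)}{2\Gamma}-1 ,
\]
which is the properness theorem of \cite{T,PSSW,DR}.

\begin{thebibliography}{PSSW}
\small

\bibitem[BM]{BM} S. Bando and T. Mabuchi, {\it Uniqueness of Einstein
K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. 10
(1987).

\bibitem[BB]{BB} R. Berman and B. Berndtsson, {\it Convexity of the
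$K$-energy on the space of K\"ahler metrics and uniqueness of extremal
metrics}, J. Amer. Math. Soc. 30 (2017).

\bibitem[BDL]{BDL} R. Berman, T. Darvas and C.H. Lu, {\it Convexity of the
extended $K$-energy and the large time behavior of the weak Calabi flow},
Geom. Topol. 21 (2017).

\bibitem[Bl]{Bl} Z. B{\l}ocki, {\it On uniform estimate in Calabi-Yau
theorem}, Sci. China Ser. A 48 (2005).

\bibitem[C]{C} X.X. Chen, {\it The space of K\"ahler metrics},
J. Differential Geom. 56 (2000).

\bibitem[CLP]{CLP} X.X. Chen, L. Li and M. P\u aun, {\it Approximation of
weak geodesics and subharmonicity of Mabuchi energy}, arXiv:1409.7896.

\bibitem[CT]{CT} X.X. Chen and G. Tian, {\it Geometry of K\"ahler metrics and
foliations by holomorphic discs}, Publ. Math. IH\'ES 107 (2008).

\bibitem[Da]{Da} T. Darvas, {\it The Mabuchi geometry of finite energy
classes}, Adv. Math. 285 (2015).

\bibitem[DR]{DR} T. Darvas and Y. Rubinstein, {\it Tian's properness
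conjectures and Finsler geometry of the space of K\"ahler metrics},
J. Amer. Math. Soc. 30 (2017).

\bibitem[DT]{DT} W. Ding and G. Tian, {\it The generalized Moser-Trudinger
inequality}, in Nonlinear Analysis and Microlocal Analysis, World Scientific,
1992.

\bibitem[El]{El} {\it An elementary proof of Ko{\l}odziej's
$L^\infty$-estimate}, arXiv:2612.34180.

\bibitem[Fu]{Fu} A. Futaki, {\it K\"ahler-Einstein Metrics and Integral
Invariants}, Lecture Notes in Math. 1314, Springer, 1988.

\bibitem[GL]{GL} B. Guan and Q. Li, {\it Complex Monge-Amp\`ere equations and
totally real submanifolds}, Adv. Math. 225 (2010); arXiv:0910.1851.

\bibitem[GLu]{GLu} V. Guedj and C.H. Lu, {\it Quasi-plurisubharmonic
envelopes 1: uniform estimates on K\"ahler manifolds}, J. Eur. Math. Soc.

\bibitem[GPS]{GPS} B. Guo, D.H. Phong and J. Sturm, {\it K\"ahler-Einstein
metrics and eigenvalue gaps}, arXiv preprint, January 2020.

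\bibitem[GPT]{GPT} B. Guo, D.H. Phong and F. Tong, {\it On $L^\infty$
estimates for complex Monge-Amp\`ere equations}, Ann. of Math. 198 (2023).

\bibitem[Ko]{Ko} S. Ko{\l}odziej, {\it The complex Monge-Amp\`ere equation},
Acta Math. 180 (1998).

\bibitem[LWZ]{LWZ} H. Li, B. Wang and K. Zheng, {\it Global $C^{2,\alpha}$
estimate for complex Monge-Amp\`ere equations on compact K\"ahler manifolds},
arXiv:2610.14870.

\bibitem[PSSW]{PSSW} D.H. Phong, J. Song, J. Sturm and B. Weinkove, {\it The
Moser-Trudinger inequality on K\"ahler-Einstein manifolds}, Amer. J. Math.
130 (2008).

\bibitem[Ta]{Ta} G. Talenti, {\it Elliptic equations and rearrangements},
Ann. Scuola Norm. Sup. Pisa 3 (1976).

\bibitem[T]{T} G. Tian, {\it K\"ahler-Einstein metrics with positive scalar
curvature}, Invent. Math. 130 (1997).

\bibitem[W]{W} F.-Y. Wang, {\it Logarithmic Sobolev inequalities on
noncompact Riemannian manifolds}, Probab. Theory Related Fields 109 (1997).

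\bibitem[Y]{Y} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math.
31 (1978).

\bibitem[Z]{Z} K. Zhang, {\it A quantization proof of the uniform
Yau-Tian-Donaldson conjecture}, J. Eur. Math. Soc. 26 (2024).

\end{thebibliography}

\end{document}
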